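\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\SO}{SO}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BJ}{\mathbb{J}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
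\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\bQ}{\breve Q}
\newcommand{\bA}{\breve{\mathbb{A}}}
\newcommand{\ho}{\mathbin{\widehat\otimes}}

\begin{document}
\title{Irreducibility of Igusa Varieties for Global Shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the irreducible components of Igusa varieties over function fields. These varieties classify global $G$-shtukas together with trivializations of all their local shtukas. For a split reductive group $G$ with simply connected derived group we show that a totally non-basic Igusa variety becomes irreducible once the determinant is fixed. There is no restriction on the curve, the characteristic, the number of legs, or the bounds. We deduce that local shtukas and divisible local Anderson modules have maximal monodromy along their central leaves, prove the discrete part of the Hecke orbit conjecture for all split groups, and count the irreducible components of Newton strata. The main tool is a comparison of point counts with the trace of a Hecke operator, which we estimate by means of a spectral gap.
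\end{abstract}

\tableofcontents

\section{Introduction}

In the theory of abelian varieties in characteristic $p$ one wants to know how much of the geometry of the moduli space is governed by the $p$-divisible group. The locus on which this group is geometrically constant is called a \emph{central leaf}, and the space of its trivializations over the leaf is an \emph{Igusa variety}. Igusa~\cite{Igusa} proved that this covering of the ordinary locus of a modular curve is irreducible, a fact on which the theory of $p$-adic modular forms rests. Chai and Oort~\cite{CO} proved the irreducibility of the non-supersingular leaves in Siegel moduli spaces and computed their monodromy. For Shimura varieties of Hodge type the components of Igusa varieties were determined by Kret and Shin~\cite{KS} and by van Hoften and Xiao~\cite{vHX}.

Over function fields one works with global shtukas instead of abelian varieties. At each of its legs a global shtuka has a local shtuka. Hartl and Singh \cite[Theorem~8.3]{HS} showed that effective local shtukas are the Dieudonn\'e modules of divisible local Anderson modules, so that they play the part of $p$-divisible groups. Central leaves and Igusa varieties were constructed in this setting by Hartl and Viehmann~\cite{HV}, Neupert~\cite{Neupert}, and in general by Hamacher and Kim~\cite{HK}. For one-dimensional formal modules Strauch~\cite{Strauch} computed the monodromy by local methods. To our knowledge the components of leaves and Igusa varieties have not been determined in general, even for $\GL_r$. Since moduli stacks of shtukas are not quasi-compact, it is not even clear that a leaf has only finitely many components with given determinant.

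In this article we solve this problem for split groups. Let $C$ be a curve over $\BF_q$ with function field $Q$ and adele ring $\BA$. Let $G$ be a split reductive group with simply connected derived group $G'$, and let $\det\colon G\to D:=G/G'$ be the projection. Fix local $G$-shtukas $b=(b_v)_{v\in S}$ over $\overline\BF_q$ at a finite set $S$ of places. The Igusa variety $\Ig^b$ classifies global $G$-shtukas with isomorphisms to $b_v$ at $v\in S$ and with full level structure outside $S$; see Definition~\ref{DefIg}. We assume that it is non-empty. We call $b$ \emph{totally non-basic} if for every simple factor of $G_\ad$ one of the Newton points of the $b_v$ is non-zero in this factor. For $\GL_r$ this says that one of the $b_v$ is not isoclinic. Some such condition is needed, because $\Ig^b$ has dimension zero when all $b_v$ are basic. We prove the following

\medskip\noindent
{\bfseries Theorem~\ref{ThmMain}.}
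{\itshape If $b$ is totally non-basic, the fibers of $\det\colon\Ig^b\to\Ig^{\det b}$ are irreducible. In particular, the irreducible components of $\Ig^b$ form a principal homogeneous space under $D(Q)\backslash D(\BA)$.}

\medskip

This includes the exceptional groups and non-minuscule bounds, which have no counterpart among Shimura varieties of Hodge type. The theorem gives the components and the monodromy groups of central leaves (Corollary~\ref{CorLeaves}) and the number of irreducible components of Newton strata (Corollary~\ref{CorNewton}). It also yields the analog of the discrete part of the Hecke orbit conjecture of Chai and Oort.

\medskip\noindent
{\bfseries Corollary~\ref{CorHecke}.}
{\itshape Let $G$ be any split connected reductive group and let $b$ be totally non-basic. Then, at every level, the prime-to-$S$ Hecke orbit of any point of the central leaf meets all irreducible components of the leaf.}

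\medskip

We do not treat non-split groups, nor the continuous part of that conjecture, which concerns the dimension of orbit closures.

As in \cite{KS}, we read off the number of components from the leading term of a point count. Kret and Shin use the stabilized trace formula for this. For shtukas the corresponding formula is a conjecture outside special cases; see \cite{HK}. We show that an inequality suffices, and that it can be proved without a trace formula or a compactification.

After a review in Section~\ref{SectIg} we prove in Section~\ref{SectMon} that $G'(Q_\ell)$ acts trivially on the set of components for $\ell\notin S$. The infinitesimal automorphisms of the local shtukas force all slopes of a rank one subobject to have the same sign, and the product formula then makes them vanish. These automorphisms were introduced for $p$-divisible groups by Caraiani and Scholze~\cite{CS} and were used to bound monodromy groups by D'Addezio and van Hoften~\cite{DvH}. Our passage from Zariski dense to full monodromy is modeled on Chai's argument~\cite{Chai}. In Section~\ref{SectTrace} we bound the elliptic trace of the $n$-th power of a Hecke operator on $G'(Q)\backslash G'(\BA)$. Only polynomially many bundles contribute to it, whereas a spectral gap saves an exponential factor for each of them. This is a variant of Margulis's idea of counting closed orbits by mixing. In Section~\ref{SectCount} we show that this trace bounds the number of points of the Igusa variety. There we use the Langlands--Kottwitz method, as developed for shtukas in \cite{NN,HK}, and a stabilizing function in the style of Labesse~\cite{Labesse}. Section~\ref{SectAppl} contains the applications.

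\subsection*{Notation}

Let $\BF_q$ have characteristic $p$, let $k=\overline\BF_q$, and let $C$ be smooth, projective and geometrically irreducible over $\BF_q$. For a place $v$ let $O_v\subset Q_v$ be the completions and $z_v$ a uniformizer. Subscripts and superscripts denote components at and away from a set of places, as in $\BA=Q_S\times\BA^S$. We put $\bQ:=k(C)$, denote its adele ring by $\bA$, and let $\bQ_v:=Q_v\ho_{\BF_q}k$. This is a product of copies of $k(\!(z_v)\!)$ indexed by the points of $C(k)$ above $v$. On $C_R:=C\times_{\BF_q}\Spec R$ and on the above rings, $\sigma$ is induced by the identity of $C$ and the $q$-Frobenius of $R$, respectively of $k$.

The group $G$ is split, connected and reductive over $\BF_q$. We fix a Borel subgroup $B$ and a split maximal torus $T_0\subset B$, and let $2\rho$ be the sum of the positive roots. Except in Corollary~\ref{CorHecke}, $G'$ is simply connected. A prime on a subgroup of $G$ or of $G(\bA)$ denotes the kernel of $\det$ in it. \emph{Regular} means regular semisimple. An element of $G'(Q_v)$ is \emph{elliptic} if it is regular and its centralizer in $G'$ is an anisotropic torus. For a $G$-bundle $\CG$ and a representation $V$ we write $V(\CG)$ for the associated vector bundle.

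\section{Review of central leaves and Igusa varieties}\label{SectIg}

Let $S$ be a finite non-empty set of places. For $v\in S$ fix a point $c_v\in C(k)$ above $v$ and an element $b_v\in G\bigl(k(\!(z_v)\!)\bigr)$. It defines the local $G$-shtuka $(L^+G,b_v\sigma^{\deg v})$. Let $\nu_v\in X_*(T_0)_{\mathbb Q}$ be its dominant Newton point, let $M_v\subset G$ be the centralizer of $\nu_v$, and put
\[
d:=\sum_{v\in S}\langle2\rho,\nu_v\rangle .
\]
We view $b_v$ in $G(\bQ_v)$, with component $1$ at the points other than $c_v$. With $b_v:=1$ for $v\notin S$ we obtain $b\in G(\bA)$. Put
\[
J_v:=\{j\in G(\bQ_v)\colon j^{-1}b_v\sigma(j)=b_v\}\qquad\text{and}\qquad\Gamma_v:=J_v\cap G(O_v\ho k).
\]
Let $\BJ\subset G(\bA)$ be the restricted product of the $J_v$ and let $\Gamma:=\prod_v\Gamma_v$. Then $\BJ=J_S\times G(\BA^S)$.

\begin{Definition}\label{DefIg}
(a) A \emph{global $G$-shtuka} with legs $c_v$ over a $k$-algebra $R$ is a $G$-bundle $\CG$ on $C_R$ with an isomorphism $\tau\colon\sigma^*\CG\to\CG$ outside the $c_v$.

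(b) The \emph{Igusa variety} $\Ig=\Ig^b$ classifies global $G$-shtukas over $R$ together with trivializations $\iota_v$ of $\CG$ over $O_v\ho R$ for all places $v$, which transform $\tau$ into $b_v\sigma$.

(c) The \emph{central leaf} $\CC$ is the image of $\Ig$ in the stack of global $G$-shtukas, with its reduced structure.
\end{Definition}

Let $\Bun_\infty$ be the scheme of $G$-bundles with trivializations at all places. The group $G(\bA)$ acts on $(\Bun_\infty)_k$ from the right by regluing, and $\Ig$ is the subscheme defined by $\sigma^*y=y\cdot b$. So $\BJ$ acts on $\Ig$, and up to equivariant isomorphism $\Ig$ only depends on the $\sigma$-conjugacy classes of the $b_v$. Since $G$-bundles on $C_k$ are generically trivial,
\begin{equation}\label{EqPoints}
\Ig(k)\;=\;G(\bQ)\big\backslash\bigl\{\,g\in G(\bA)\colon\ \beta(g):=g\,b\,\sigma(g)^{-1}\in G(\bQ)\,\bigr\}.
\end{equation}
By Kottwitz~\cite{Kottwitz} we may, and until the end of Section~\ref{SectCount} we do, choose $b_v\in M_v(\bQ_v)$ such that for all sufficiently divisible $s$
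\begin{equation}\label{EqDecent}
\sigma^s(b)=b\qquad\text{and}\qquad b\,\sigma(b)\cdots\sigma^{s-1}(b)\;=\;\bigl(z_v^{\,s\nu_v/\deg v}\bigr)_{v\in S}\;=\;\delta\zeta .
\end{equation}
Here $\delta\in T_0'(Q_S)$ is central in the $M_v$ and in $\BJ$, and $\zeta\in Z(Q_S)$ for the maximal central torus $Z$ of $G$. Moreover, $J_v\subset M_v(\bQ_v)$ is the group of rational points of an inner form of $M_v$. By \eqref{EqDecent} the scheme $\Ig$ descends to $\BF_{q^s}$ and its $q^s$-Frobenius is the automorphism $\delta\zeta$. In particular, $\Ig$ is perfect.

\begin{Theorem}[{\cite[Theorem~1.4]{HK}; \cite[\S\,6]{HV} and \cite{Neupert} for the dimension}]\label{ThmLeaf}
The leaf $\CC$ is a locally closed substack. It is a smooth Deligne--Mumford stack, locally of finite type and of pure dimension $d$ over $k$. The scheme $\Ig$ is a pro-\'etale $\Gamma$-torsor over the perfection of $\CC$.
\end{Theorem}

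So for an open subgroup $K\subset\Gamma$ the stack $\Ig_K:=[\Ig/K]$ is the perfection of a finite \'etale covering of $\CC$, and its connected components are irreducible.

For the split torus $D$ the scheme $\Ig^{\det b}$ has dimension zero, and by \eqref{EqPoints} its points form a principal homogeneous space under $\bigl(D(\bQ)\backslash D(\bA)\bigr)^\sigma=D(Q)\backslash D(\BA)$. The map $\det\colon\BJ\to D(\BA)$ is open and surjective. Indeed, an inner form of $M_v'$ has simply connected derived group and split cocenter, and hence trivial $H^1$. We fix a fiber
\[
X\;\subset\;\Ig\qquad\text{of}\qquad\det\colon\Ig\to\Ig^{\det b}.
\]
The group $\BJ'$ acts on $X$. For an open subgroup $K\subset\Gamma'$ we put $X_K:=[X/K]$.

\begin{Lemma}\label{LemFrob}
The stack $X_K$ is open and closed in $\Ig_{\tilde K}$ for an open subgroup $\tilde K\subset\Gamma$. If $s$ is sufficiently divisible, $X_K$ descends to $\BF_{q^s}$ and $\delta$ induces its $q^s$-Frobenius.
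\end{Lemma}

\begin{proof}
Choose an open normal subgroup $K_1\subset\Gamma$ with $K_1'\subset K$ and $\det K_1\cap D(Q)=1$, and put $\tilde K:=KK_1$. Then $X_K$ is a fiber of the map from $\Ig_{\tilde K}$ to the discrete set $\Ig^{\det b}/\det\tilde K$. Since $\Ig\neq\emptyset$, the idele $\det b$ has degree zero by \eqref{EqPoints}, and hence so has $\zeta$. After replacing $s$ by a multiple we therefore have $\zeta\in Z(Q)K_1$. As $Z(Q)$ acts trivially on $\Ig$, the elements $\delta$ and $\delta\zeta$ then act in the same way on $\Ig_{\tilde K}$.
\end{proof}

\begin{Remark}\label{RemHarder}
We will use Harder's reduction theory \cite{Harder68,Harder69} in the following form. There is a constant $c$ such that every generically trivial $G$-bundle on $C$, or on $C$ over an algebraically closed field, has a reduction to $B$ whose degree $\mu\in X_*(T_0)$ satisfies $\langle\alpha,\mu\rangle\ge-c$ for all simple roots $\alpha$. If $V$ is irreducible with highest weight $\omega$, such a reduction defines a line subbundle of $V(\CG)$ of degree $\langle\omega,\mu\rangle$.
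\end{Remark}

\section{Monodromy away from the legs}\label{SectMon}

From now on $b$ is totally non-basic.

\begin{Proposition}\label{PropSub}
Let $Y$ be an irreducible scheme which is \'etale over $\CC$, let $L=k(Y)$, and let $V$ be a representation of $G_\ad$. Then every $\tau$-stable subspace of the generic fiber $V(\CG)_{L(C)}$ is stable under the algebraic group $\Aut(\CG_{L(C)})$.
\end{Proposition}

\begin{proof}
Passing to an exterior power we may assume that the subspace is a line. After shrinking $Y$ we may assume that $Y$ is affine and that the line extends to a line subbundle $\CL\subset V(\CG)$ on $C\times Y$. Let $\Spec R$ be a connected component of $Y\times_\CC\Ig$. By Theorem~\ref{ThmLeaf} the ring $R$ is a domain. For $v\in S$ the trivialization $\iota_v$ transforms $\CL$ into a $b_v\sigma$-stable direct summand $\CL_v\subset V\otimes(Q_v\ho R)$.

\smallskip\noindent
1. \emph{$\CL_v$ is generated by a vector $w\in V\otimes\bQ_v$ of a single $\nu_v$-weight $\lambda_v$.}
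Let $\bar R$ be an algebraically closed field containing $R$. On each factor $\bar R(\!(z_v)\!)$ our line is stable under $(b_v\sigma)^s=\delta_v\sigma^s$, and so it has a generator $w$ with $\delta_v\sigma^s(w)=z_v^aw$ for an integer $a$. Decomposing $w$ into $\nu_v$-weight vectors and comparing valuations, we see that only one weight occurs and that $\sigma^s(w)=w$. The weight is the same on all factors, because $b_v\sigma$ permutes them and $b_v\in M_v(\bQ_v)$. The direct summands $\CL_v$ and $(Q_v\ho R)\,w$ agree over $\bar R$, hence over $R$.

\smallskip\noindent
2. \emph{The vector $w$ is fixed by the group $U$ generated by the root groups $U_\alpha$ with $\langle\alpha,\nu_v\rangle<0$.}
Put $\Lambda_0:=k[x^{1/p^\infty}]$ and $\Lambda:=\Lambda_0/(x)$, and let $F(u):=b_v\sigma(u)b_v^{-1}$. Suppose that $u\in U(O_v\ho\Lambda)$ satisfies $F(u)=u$ and reduces to $1$ modulo the maximal ideal of $\Lambda$. View a $k$-point of $\Spec R$ as a $\Lambda$-point and change its trivialization $\iota_v$ by $u$. This gives another $\Lambda$-point of $\Spec R$ above the same $\Lambda$-point of $Y$. By Step~1 it follows that $u$ preserves the line generated by $w$. Since $u-1$ lowers weights, $uw=w$.

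Such elements $u$ can be constructed as follows. On $U(Q_v\ho\Lambda_0)$ the map $F$ is bijective, and $F^{-s}$ multiplies all root coordinates by positive powers of $z_v$ after applying $\sigma^{-s}$. Let $u_0\equiv1\bmod x$ be sufficiently close to $1$. Then
\[
u\;:=\;F^{-1}(u_0)\,F^{-2}(u_0)\,F^{-3}(u_0)\cdots
\]
converges in $U(O_v\ho\Lambda_0)$ and satisfies $F(u)=u_0u$. So its image over $\Lambda$ fixes $w$.

For $a>0$ let $U_{\ge a}$, respectively $U_{>a}$, be generated by the $U_\alpha$ with $-\langle\alpha,\nu_v\rangle\ge a$, respectively $>a$. Assume that $U$ does not fix $w$, and take $a$ maximal such that $U_{\ge a}$ does not fix $w$. Then $u\mapsto uw-w$ factors through the vector group $N:=U_{\ge a}/U_{>a}$, on which $F$ acts $\sigma$-linearly. Let $P$ be the non-zero component of this map of largest $\nu_v$-weight. It is an additive polynomial map, and it is homogeneous by equivariance under $\nu_v$. So its degree is a power $p^e$. For small $\xi\in N(\bQ_v)$ take for $u_0$ a product of root elements in $U_{\ge a}$ which lifts $x\xi$. Over $\Lambda$ we obtain
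\[
0\;=\;P(u)\;=\;P\Bigl(\sum_{n\ge1}x^{1/q^n}F^{-n}\xi\Bigr)\;=\;\sum_{n\ge1}x^{p^e/q^n}P(F^{-n}\xi).
\]
Hence $P(F^{-n}\xi)=0$ as soon as $q^n>p^e$. So $P$ vanishes on a neighborhood of $0$ in $N(\bQ_v)$, a contradiction.

\smallskip\noindent
3. Let $w_\chi\ne0$ be a $T_0$-weight component of $w$. It is also fixed by $U$. For each root $\alpha$ with $\langle\alpha,\nu_v\rangle>0$ the representation theory of $\mathrm{SL}_2$ gives $\langle\chi,\alpha^\vee\rangle\le0$, and equality implies that $U_\alpha$ fixes $w_\chi$. On each simple factor of $G_\ad$ the coweight $\nu_v$ is a positive multiple of $\sum_{\langle\alpha,\nu_v\rangle>0}\langle\alpha,\nu_v\rangle\,\alpha^\vee$. Therefore $\lambda_v=\langle\chi,\nu_v\rangle\le0$. If $\lambda_v=0$, then $w$ is fixed by $U$ and by its opposite, and hence by every simple factor in which $\nu_v\neq0$.

Now $\tau^s\colon\sigma^{s*}\CL\dashrightarrow\CL$ is a rational map between line bundles of equal degree on $C_L$. It is an isomorphism outside $S$ and has order $s\lambda_v/\deg v$ at each of the $\deg v$ points above $v\in S$. Thus $\sum_v\lambda_v=0$, and all $\lambda_v$ vanish. Since $b$ is totally non-basic, every simple factor stabilizes $\CL$.
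\end{proof}

\begin{Corollary}\label{CorFinite}
The stack $X_{\Gamma'}$ has a dense quasi-compact open substack. In particular, every $X_K$ has only finitely many connected components.
\end{Corollary}

\begin{proof}
Let $V$ be an irreducible representation of $G_\ad$ with regular highest weight. There is an effective divisor $E$ on $C$ with $\tau(\sigma^*V(\CG))\subset V(\CG)(E)$ on all of $\CC$. Let $L$ be as in Proposition~\ref{PropSub}. If two consecutive Harder--Narasimhan slopes of $V(\CG)$ on $C_L$ differed by more than $\deg E$, the corresponding step of the filtration would be $\tau$-stable. The proposition excludes this. As $V(\CG)$ has degree zero, its slopes are bounded independently of $Y$. On $X$ the degree of $\det\CG$ is fixed. So at the generic points of $X_{\Gamma'}$ only finitely many $\mu$ occur in Remark~\ref{RemHarder}, and these points lie above a quasi-compact open substack of $\Bun_G$. Finally, $\CC\to\Bun_G$ is of finite type.
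\end{proof}

\begin{Proposition}\label{PropDense}
For $\ell\notin S$ the geometric monodromy group of the torsor $X\to X_K$ over any component of $X_K$ has Zariski dense image in $G'_{Q_\ell}$.
\end{Proposition}

\begin{proof}
Take $Y$ as in Proposition~\ref{PropSub} whose perfection maps to the given component. It descends to a finite field, and $L$ descends to a finitely generated field $L_0$. Put $A:=\Gamma(C\smallsetminus S,\mathcal O_C)$. For representations $V$ of $G_\ad$, the restrictions of the $V(\CG)$ to $\Spec(A\otimes L_0)$ are $A$-motives in the sense of \cite{Stalder}, where several infinite places are allowed. As $\tau$ is bijective there, we may choose any closed point different from $\ell$ as their characteristic, after enlarging the finite field. Consider the Tannakian category which they generate up to isogeny.

Let $\mathcal H\subset\Aut(\CG_{L_0(C)})_\ad$ be the automorphism group of the functor ``generic fiber''. Since $\tau$ identifies this fiber functor with its pullback under $\sigma$, the ideal of $\mathcal H$ is $\tau$-stable. Applying Proposition~\ref{PropSub} to the finite dimensional subrepresentations of $\BF_q[G_\ad]$ under conjugation, we find that $\mathcal H$ is normal.

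By the theorem of Tamagawa and Stalder \cite[Theorem~1.2(a)]{Stalder}, the Zariski closure $H\subset G_{\ad,Q_\ell}$ of the image of the Galois group of $L_0$ is the automorphism group of the fiber functor ``rational $\ell$-adic Tate module''. So $H$ is smooth and normal, that is, a product of simple factors. If a factor were missing, the $A$-motive attached to its Lie algebra would be trivial up to isogeny, and all $\nu_v$ would vanish in this factor. Therefore $H=G_\ad$. The geometric monodromy group contains the commutator subgroup of the arithmetic one, and the proposition follows.
\end{proof}

Let $H$ be a split, simply connected, almost simple group over a non-archimedean local field $E_0$. We recall two theorems. By Tits and Prasad \cite[Theorem~(T)]{Prasad82} every proper open subgroup of $H(E_0)$ is compact. By Prasad~\cite{Prasad77}, see also \cite[Chapter~II, \S\,5]{Margulis}, every proper closed subgroup of finite covolume is discrete.

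\begin{Lemma}\label{LemCocompact}
Let $\Sigma\subset H(E_0)$ be a closed cocompact subgroup which has a Zariski dense compact open subgroup $\Pi$. Then $\Sigma=H(E_0)$.
\end{Lemma}

\begin{proof}
By Pink \cite[Theorem~0.2]{Pink} there are a closed subfield $E_1\subset E_0$ of finite index, an absolutely simple adjoint group $H_1$ over $E_1$, and an isogeny $\phi\colon H_{1,E_0}\to H_\ad$ with non-zero derivative, with the following properties. The image of $\Pi$ lies in $\phi(H_1(E_1))$, and the closure of $[\Pi,\Pi]$ is the image of an open subgroup of $\tilde H_1(E_1)$ under the induced isogeny $\tilde\phi$ of universal coverings. The triple $(E_1,H_1,\phi)$ is unique up to unique isomorphism and does not change when $\Pi$ is replaced by an open subgroup; see \cite[\S\,3]{Pink}.

Since $\Sigma$ commensurates $\Pi$, it acts on $H_1$ by automorphisms over $E_1$. A subgroup of finite index acts by inner automorphisms and thus maps into $\phi(H_1(E_1))$. The universal coverings are proper with cocompact image on rational points. Hence the closed subgroup $\tilde\phi(\tilde H_1(E_1))\subset H(E_0)$ is cocompact. It is unimodular, so it has finite covolume, and it is not discrete. So it equals $H(E_0)$, and therefore $\Pi$ is open in $H(E_0)$. Now $\Sigma$ is open and not compact.
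\end{proof}

\begin{Theorem}\label{ThmMon}
For $\ell\notin S$ the group $G'(Q_\ell)$ acts trivially on $\pi_0(X)=\varprojlim\pi_0(X_K)$.
\end{Theorem}

\begin{proof}
Let $H$ be a simple factor of $G'$. Write $\BJ'=H(Q_\ell)\times\BJ''$ and let $K''\subset\BJ''\cap\Gamma$ be open. Let $\Sigma\subset H(Q_\ell)$ be the stabilizer of a point of $\pi_0(X)/K''$. It is closed, and $\Sigma\backslash H(Q_\ell)/H(O_\ell)$ is finite by Corollary~\ref{CorFinite}. The group $\Sigma\cap H(O_\ell)$ is the projection of a geometric monodromy group at level $H(O_\ell)\times K''$, and is Zariski dense by Proposition~\ref{PropDense}. So $\Sigma=H(Q_\ell)$ by Lemma~\ref{LemCocompact}. This holds for all $K''$ and all $H$.
\end{proof}

\section{An upper bound for the trace of a Hecke operator}\label{SectTrace}

We fix a place $\ell\notin S$ and a Haar measure on $G'(\BA)$. The quotient $[G']:=G'(Q)\backslash G'(\BA)$ has finite volume by \cite{Harder69}. For a non-negative $f\in C_c^\infty(G'(\BA))$ let $R(f)$ be the convolution operator on $L^2([G'])$, and put
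\[
\Tr(f)\;:=\;\int_{[G']}\ \sum_{\gamma\in G'(Q)}f(x^{-1}\gamma x)\,dx .
\]
We abbreviate $M'(O_S):=\prod_{v\in S}M'_v(O_v)$, and likewise for $M'(Q_S)$. Let $I=\prod_{v\in S}I_v$ be a product of proper principal congruence subgroups of the $G'(O_v)$, and let $m\in M'(O_S)$. Let $f^S\in C_c^\infty(G'(\BA^S))$ be non-negative and supported on elements which are elliptic at $\ell$. In this section we study the functions
\[
f^*_n\;:=\;\mathbf 1_{I\delta^nmI}\otimes f^S\qquad(n\ge1).
\]
They are bi-invariant under $K^*:=I\times K^{*S}$ for a principal congruence subgroup $K^{*S}$. Let $L^2_0$ be the space of $K^*$-invariant functions in $L^2([G'])$ with integral zero, and let $e_I$ be the projector onto the $I$-invariants. Since $m$ normalizes $I$, the Iwahori decomposition of $I$ shows that
\begin{equation}\label{EqIwahori}
\vol(I\delta^nmI)=q^{snd}\vol(I)\qquad\text{and}\qquad e_I\delta^ne_I=(e_I\delta e_I)^n .
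\end{equation}

\begin{Lemma}\label{LemGap}
The norm of $e_I\delta^ne_I$ on $L^2_0$ is $O(\theta^n)$ for some $\theta<1$.
\end{Lemma}

\begin{proof}
By \eqref{EqIwahori} it suffices to find one $n$ for which the norm is less than $1$. The operator is a product over the simple factors of $G'$ and over $v\in S$ of commuting operators of norm at most $1$. So we may assume that $G'$ is almost simple, and consider the factor at a place $v$ where $\nu_v$ is not central. By strong approximation~\cite{Prasad77} we have $[G']/K^{*v}=\Delta\backslash G'(Q_v)$ for a lattice $\Delta$.

The open subgroup generated by $I_v$ and $\delta^{-n}I_v\delta^n$ contains root elements $x_\alpha(z_v^a)$ and $x_{-\alpha}(z_v^{a-a'n})$ for some root $\alpha$ and constants $a,a'>0$. For large $n$ their product generates an unbounded group, so this open subgroup is $G'(Q_v)$. Assume that the norm equals $1$ for such an $n$. Then there are $I_v$-invariant unit vectors $\xi_i$ of integral zero with $\|e_{I_v}\delta_v^n\xi_i\|\to1$. They are asymptotically invariant under $\delta^{-n}I_v\delta^n$, and hence under each compact subset of $G'(Q_v)$. But by Bekka and Lubotzky \cite[Theorem~1]{BL}, the functions of integral zero on $\Delta\backslash G'(Q_v)$ contain no such sequence.
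\end{proof}

\begin{Lemma}\label{LemCusp}
Let $\mathcal X_n$ be the set of $x\in[G']/K^*$ such that $f_n^*(x^{-1}\gamma x)\ne0$ for some $\gamma\in G'(Q)$. Then $\#\mathcal X_n=O(n^{\operatorname{rk}G'})$.
\end{Lemma}

\begin{proof}
Each $x$ defines a $G'$-bundle $\CG_x$ on $C$, and each bundle comes from a bounded number of $x$. Choose a reduction of degree $\mu$ as in Remark~\ref{RemHarder}. The number of bundles which have such a reduction is bounded independently of $\mu$. Indeed, $\operatorname{Pic}^0(C)$ is finite, and the line bundles attached to the positive roots have degree bounded below, hence $H^1$ of bounded size. It remains to show that $\langle\alpha,\mu\rangle=O(n)$ for $x\in\mathcal X_n$ and every simple root $\alpha$.

Let $V$ be irreducible with highest weight the fundamental weight $\omega$ belonging to $\alpha$. The element $\gamma$ induces a morphism $V(\CG_x)\to V(\CG_x)(E_n)$, where $E_n$ is a divisor of degree $O(n)$ which does not depend on $x$ and $\gamma$. Being elliptic at $\ell$, the element $\gamma$ lies in no proper parabolic subgroup defined over $Q$. So it does not preserve the highest weight line, which has degree $\langle\omega,\mu\rangle$. The quotient of $V(\CG_x)$ by this line is a successive extension of line bundles of degree at most $\langle\omega-\alpha,\mu\rangle+O(1)$. We conclude that $\langle\alpha,\mu\rangle\le\deg E_n+O(1)$.
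\end{proof}

\begin{Proposition}\label{PropTrace}
For $n\to\infty$ we have $\Tr(f_n^*)\le\bigl(1+o(1)\bigr)\int_{G'(\BA)}f_n^*$.
\end{Proposition}

\begin{proof}
Let $\epsilon_x$ be the characteristic function of $xK^*\subset[G']$, scaled to have norm $1$. Then $\Tr(f_n^*)=\sum_{x\in\mathcal X_n}\langle R(f_n^*)\epsilon_x,\epsilon_x\rangle$. Write $\epsilon_x$ as the sum of a constant and an element of $L^2_0$. The constant has squared norm $\vol(xK^*)/\vol([G'])$, and these numbers add up to at most $1$. On constants $R(f_n^*)$ is multiplication by $\int f_n^*$, and on $L^2_0$ its norm is at most $\|e_I\delta^ne_I\|\int f_n^*$. Therefore
\[
\Tr(f_n^*)\;\le\;\bigl(1+\#\mathcal X_n\cdot\|e_I\delta^ne_I\|\bigr)\int f_n^*\,,
\]
and the two lemmas finish the proof.
\end{proof}

\section{Counting points on Igusa varieties}\label{SectCount}

Let $K=\prod_vK_v\subset\Gamma'$ be open with $K_\ell=G'(O_\ell)$, and let $r$ be the number of components of $X_K$. We assume $K$ to be so small at one further place outside $S$ that $X_K$ has a dense open subscheme; this is possible by Corollary~\ref{CorFinite}. Choose $s$ as in Lemma~\ref{LemFrob} such that the $i$-th component contains the perfection of a smooth geometrically irreducible variety $Y_i$ over $\BF_{q^s}$ as a dense open subscheme. We normalize the Haar measures on the $J'_v$ by $\vol(K_v)=1$, and use the same measure on $G'(Q_v)=J_v'$ for $v\notin S$.

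Let $\chi\colon G'\to\Fc$ be the quotient by conjugation. It has a section by Steinberg~\cite{Steinberg}, and it maps $J_v'$ to $\Fc(Q_v)$. For regular $a\in\Fc(Q_v)$, the centralizers of all $h$ in $J_v'$ or $G'(Q_v)$ with $\chi(h)=a$ are canonically isomorphic tori. We use the same measure on all of them to form the orbital integrals $O_h$. We write $\SO_a$ for the sum of the $O_h$ over all conjugacy classes with $\chi(h)=a$, and use the same notation for restricted products over places.

\begin{Lemma}\label{LemStable}
There is a non-zero, non-negative, locally constant class function $f_\ell$ on $K_\ell$, supported on elliptic elements, such that $O_h(f_\ell)$ only depends on $\chi(h)$.
\end{Lemma}

\begin{proof}
Let $T\subset G'_{Q_\ell}$ be an anisotropic maximal torus, for example the unramified Coxeter torus. Let $T\cong T_i\subset G'$ represent the finitely many conjugacy classes of embeddings which are stably conjugate to the given one. Choose a non-empty compact open set $\omega\subset T(Q_\ell)$ of regular elements on which $\chi$ is injective, so close to $1$ that its images $\omega_i\subset T_i(Q_\ell)$ lie in $K_\ell$. Let $\Omega_i$ be the union of the $K_\ell$-conjugates of $\omega_i$. It is compact and open. On $\omega_j$ the orbital integral of $\mathbf 1_{\Omega_i}$ is zero for $j\ne i$, and equals $c_i:=\vol\bigl(T_i(Q_\ell)\backslash T_i(Q_\ell)K_\ell\bigr)$ for $j=i$. We take $f_\ell:=\sum_ic_i^{-1}\mathbf 1_{\Omega_i}$.
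\end{proof}

Let $\Omega\subset K_S$ be a compact open subset, stable under $K_S$-conjugation, whose elements are regular in $M_v$ at all $v\in S$. For $\kappa\in K_v$ and $n\ge1$, the element $\delta^n_v\kappa$ is regular in $G$ if and only if $\kappa$ is regular in $M_v$, because $|\alpha(\delta_v)|\ne1$ for the roots $\alpha$ outside $M_v$. On $\BJ'$ we consider the functions
\[
f\;:=\;\mathbf 1_\Omega\otimes f^S\quad\text{with}\quad f^S:=f_\ell\otimes\mathbf 1_{K^{S\cup\{\ell\}}}\,,\qquad\text{and}\qquad f_n(h):=f(\delta^{-n}h).
\]
The group $\BJ'$ acts on $\mathcal P:=\{(y,h)\in X(k)\times\BJ'\colon yh=y\}$ by $(y,h)j=(yj,j^{-1}hj)$. We put
\begin{equation}\label{EqN}
N_n\;:=\sum_{(y,h)\in\mathcal P/K}\frac{f_n(h)}{\#\mathrm{Stab}_K(y,h)}\;=\sum_{(y,h)\in\mathcal P/\BJ'}\ \int_{\mathrm{Stab}(y,h)\backslash\BJ'}f_n(j^{-1}hj)\,dj .
\end{equation}
By \eqref{EqPoints} the points $y\in X(k)$ are the cosets $G'(\bQ)g$ for which $\det g$ has a prescribed value and $\beta(g)\in G(\bQ)$. The equation $yh=y$ means that
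\begin{equation}\label{EqGamma}
\gamma:=ghg^{-1}\in G'(\bQ),\qquad\text{and then}\qquad\beta(g)\,\sigma(\gamma)\,\beta(g)^{-1}=\gamma .
\end{equation}

\begin{Lemma}\label{LemLower}
For every $\varepsilon>0$ one can choose $\Omega$ such that $\limsup\limits_{n\to\infty}q^{-snd}N_n\ge(r-\varepsilon)\int f_\ell$.
\end{Lemma}

\begin{proof}
The automorphism $\delta$ of $X$ commutes with $K$ and lifts the Frobenius of $X_K$. It therefore descends the $K$-torsor $X$ to $Y_i$. Let $\Pi_i\subset K$ be the resulting arithmetic monodromy group. If $y\in X(k)$ lies above a point of $Y_i(\BF_{q^{sn}})$, the Frobenius element $\kappa_y\in K$ is characterized by $y\,\delta^n\kappa_y=y$. Hence $N_n\ge\sum_i\sum_{Y_i(\BF_{q^{sn}})}f(\kappa_y)$. By the Chebotarev density theorem the right hand side, divided by $q^{snd}$, converges in the Ces\`aro sense to $\sum_i\int_{\Pi_i}f$, where $\Pi_i$ has mass $1$. By Theorem~\ref{ThmMon} we have $\Pi_i=K_\ell\times\Pi_i^\ell$. So it suffices to show for $v\in S$ that the elements of $\Pi_i$ which are not regular in $M_v$ form a null set.

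Otherwise take an irreducible subvariety of minimal dimension in the non-regular locus whose preimage in $\Pi_i$ has positive measure. Its distinct translates under $\Pi_i$ meet in null sets, so there are only finitely many of them. Therefore the preimage contains a coset of an open subgroup. By the Chebotarev density theorem there is then a point $y$ for which $h=\delta^n\kappa_y$ is regular at $\ell$, but not at $v$. This contradicts \eqref{EqGamma}.
\end{proof}

\begin{Lemma}\label{LemTransfer}
There are a group $I$ as in Section~\ref{SectTrace}, finitely many $m_i\in M'(O_S)$, and constants $a_i\ge0$, such that for all $n\ge1$ the function $\psi_n:=\sum_ia_i\mathbf 1_{I\delta^nm_iI}$ on $G'(Q_S)$ satisfies
\begin{enumerate}
\item[(a)] $\int\psi_n=q^{snd}\vol(\Omega)$,
\item[(b)] $\SO_a(\mathbf 1_{\delta^n\Omega})\le\SO_a(\psi_n)$ for all regular $a\in\Fc(Q_S)$.
\end{enumerate}
\end{Lemma}

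\begin{proof}
Let $\Fc_M$ be the quotient of $M'$ by conjugation. The stable orbital integrals of $\mathbf 1_\Omega$ on the inner form $J_S'$ of $M'(Q_S)$ define a locally constant function with compact support in the regular part of $\Fc_M(Q_S)$. This support lies in $\Fc_M(O_S)$. Since the derived groups of the $M'_v$ are simply connected, Steinberg's section lifts each of its points to $M'(O_S)$. The characteristic function of a small neighborhood of such a lift has locally constant, positive stable orbital integrals near this point. Multiplying these characteristic functions by functions on $\Fc_M(Q_S)$ and adding up, we obtain a locally constant function $\varphi\ge0$ on $M'(O_S)$ with the same stable orbital integrals as $\mathbf 1_\Omega$. The Weyl integration formula gives $\int\varphi=\vol(\Omega)$.

Choose $I$ such that $\varphi$ is invariant under $I_M:=I\cap M'(O_S)$, and put
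\[
\psi_n\;:=\;\frac{\vol(I_M)}{\vol(I)}\sum_{m\in M'(O_S)/I_M}\varphi(m)\,\mathbf 1_{I\delta^nmI}\,.
\]
Then (a) follows from \eqref{EqIwahori}. Let $\gamma\in M'(Q_S)$ be regular in $G$ with centralizer $T\subset M'(Q_S)$. We have
\[
\frac{O_\gamma(\mathbf 1_{I\delta^nmI})}{\vol(I)}\;=\sum_{\substack{x\in T\backslash G'(Q_S)/I\\ x^{-1}\gamma x\in I\delta^nmI}}\frac1{\vol(T\cap xIx^{-1})}\;\ge\sum_{\substack{x\in T\backslash M'(Q_S)/I_M\\ x^{-1}\gamma x\in\delta^nmI_M}}\frac1{\vol(T\cap xI_Mx^{-1})}\,.
\]
So $O_\gamma(\psi_n)$ is at least the orbital integral of $\varphi(\delta^{-n}\,\cdot\,)$ in $M'(Q_S)$. Moreover, an element of $G'(Q_S)$ which conjugates one element of $\delta^nM'(O_S)$ into another normalizes the unipotent groups which they contract and expand, and so lies in $M'(Q_S)$. Thus distinct conjugacy classes of $M'(Q_S)$ which meet $\delta^nM'(O_S)$ remain distinct in $G'(Q_S)$. Summing over the classes above $a$ proves (b).
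\end{proof}

\begin{Proposition}\label{PropCompare}
For all $n\ge1$ we have $N_n\le\Tr(\psi_n\otimes f^S)$.
\end{Proposition}

\begin{proof}
Let $(y,h)$ contribute to the second sum in \eqref{EqN}. By \eqref{EqGamma} the point $a:=\chi(\gamma)$ is fixed by $\sigma$, so $a\in\Fc(Q)$. Choose $\gamma_a\in G'(Q)$ above $a$. It is elliptic at $\ell$. Let $T$ be its centralizer in $G'$. By Tate--Nakayama duality the sequence
\[
H^1(Q,T)\longrightarrow\bigoplus_vH^1(Q_v,T)\longrightarrow X_*(T)_{\mathrm{Gal}_Q}
\]
is exact, and $H^1(Q_\ell,T)=X_*(T)_{\mathrm{Gal}_{Q_\ell}}$ surjects onto the last group, because $T$ is anisotropic at $\ell$. Hence
\begin{equation}\label{EqTN}
H^1(Q,T)\longrightarrow\bigoplus_{v\ne\ell}H^1(Q_v,T)
\end{equation}
is surjective. Let $e$ be the order of its finite kernel, and put
\[
c(a)\;:=\;e\cdot\vol\bigl(T(Q)\backslash T(\BA)\bigr)\cdot O_{\gamma_a}(f_\ell)\cdot\SO_a(\mathbf 1_{K^{S\cup\{\ell\}}}).
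\]

Since $H^1(Q,G')=1$ by Harder~\cite{Harder75}, the $G'(Q)$-conjugacy classes above $a$ correspond to the elements of $H^1(Q,T)$. The $G'(\BA^\ell)$-conjugacy classes above $a$ are classified by the target of \eqref{EqTN}, so each of them comes from exactly $e$ rational classes. By Lemma~\ref{LemStable} the contribution of $a$ to $\Tr(\psi_n\otimes f^S)$ is therefore equal to $c(a)\SO_a(\psi_n)$. By Lemma~\ref{LemTransfer}(b) it remains to show that its contribution to $N_n$ is at most $c(a)\SO_a(\mathbf 1_{\delta^n\Omega})$.

As $H^1(\bQ,T)=1$ by Tsen's theorem, we may choose the representative $g$ of $y$ such that $\gamma=\gamma_a$. Then $\beta(g)$ lies in the maximal torus of $G$ which contains $T$. It is unique up to $\sigma$-conjugation by $T(\bQ)$, and it determines $g\BJ'$, hence the orbit of $(y,h)$. The stabilizer of $(y,h)$ is $g^{-1}T(Q)g$ and the centralizer of $h$ in $\BJ'$ is $g^{-1}T(\BA)g$. So this orbit contributes $\vol\bigl(T(Q)\backslash T(\BA)\bigr)O_h(f_n)$, and the factor at $\ell$ is $O_{\gamma_a}(f_\ell)$ by Lemma~\ref{LemStable}. We must therefore show that at most $e$ orbits yield the same conjugacy class of $h$ away from $\ell$.

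Let $g_1,g_2$ belong to two such orbits, and put $t:=\beta(g_2)\beta(g_1)^{-1}\in T(\bQ)$. After multiplying $g_2$ by an element of $\BJ'$ we have $g_1^{-1}\gamma_ag_1=g_2^{-1}\gamma_ag_2$ away from $\ell$. So for $v\ne\ell$ the element $x_v:=(g_2g_1^{-1})_v$ lies in $T(\bQ_v)$, and $t=x_v\sigma(x_v)^{-1}$. Choose $u\ge1$ with $\sigma^u(t)=t$ and put $t_u:=t\,\sigma(t)\cdots\sigma^{u-1}(t)\in T(Q)$. The powers $t_u^i=x_v\sigma^{ui}(x_v)^{-1}$ are bounded at every $v\ne\ell$. They are also bounded at $\ell$, because $T(Q_\ell)$ is compact. So $t_u$ has finite order, and after enlarging $u$ we have $t_u=1$ and $\sigma^u(x_v)=x_v$. Thus $t$ defines a cocycle of $\mathrm{Gal}(\BF_{q^u}/\BF_q)$ whose class lies in the kernel of \eqref{EqTN}. For fixed $g_1$ this class determines $\beta(g_2)$ up to $\sigma$-conjugation by $T(\bQ)$, and hence the second orbit.
\end{proof}

We can now prove our main result.

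\begin{Theorem}\label{ThmMain}
If $b$ is totally non-basic, the fibers of $\det\colon\Ig^b\to\Ig^{\det b}$ are irreducible. In particular, the irreducible components of $\Ig^b$ form a principal homogeneous space under $D(Q)\backslash D(\BA)$.
\end{Theorem}

\begin{proof}
Choose $\Omega$ as in Lemma~\ref{LemLower} for $\varepsilon=\frac12$. Propositions~\ref{PropCompare} and~\ref{PropTrace} and Lemma~\ref{LemTransfer}(a) yield
\[
\bigl(r-\tfrac12\bigr)\int f_\ell\;\le\;\limsup_{n\to\infty}\,q^{-snd}\Tr(\psi_n\otimes f^S)\;\le\;\vol(\Omega)\int f_\ell\;\le\;\int f_\ell\,.
\]
So $r=1$. This holds for all sufficiently small $K^\ell$, and by Theorem~\ref{ThmMon} the set $\pi_0(X_K)$ does not depend on $K_\ell$. Hence all $X_K$ are connected, and irreducible by Theorem~\ref{ThmLeaf}. Their limit $X$ along finite \'etale surjections is irreducible as well.
\end{proof}

\section{Central leaves, Hecke orbits and Newton strata}\label{SectAppl}

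In this section $b$ is totally non-basic, but the $b_v$ are again arbitrary in their $\sigma$-conjugacy classes. For an open subgroup $K^S\subset\Gamma^S$, the stack $\Ig_{\Gamma_S\times K^S}$ is the perfection of the central leaf with level structure $K^S$.

\begin{Corollary}\label{CorLeaves}
Let $K\subset\Gamma$ be an open subgroup.
\begin{enumerate}
\item[(a)] The irreducible components of $\Ig_K$ form a principal homogeneous space under the group $D(Q)\backslash D(\BA)/\det K$.
\item[(b)] Over each component the geometric monodromy group of $\Ig\to\Ig_K$ equals $\{\kappa\in K\colon\det\kappa\in D(\BF_q)\}$.
\end{enumerate}
\end{Corollary}

\begin{proof}
By Theorem~\ref{ThmMain} the group $K$ acts on the set of components of $\Ig$ through $\det\colon K\to D(Q)\backslash D(\BA)$. The orbits give (a). The stabilizers give (b), because $D(Q)\cap\prod_vD(O_v)=D(\BF_q)$.
\end{proof}

\begin{Example}
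Let $G=\GL_r$. Then our objects are the global shtukas of \cite[Definition~6.1]{HS}. After a Tate twist the local shtuka $b_v$ is effective, and by \cite[Theorem~8.3]{HS} it corresponds to a divisible local Anderson module whose automorphism group is anti-isomorphic to $\Gamma_v$. Assume that one of these modules is not isoclinic, and consider the locus of global shtukas whose divisible local Anderson modules are geometrically isomorphic to the given ones. Corollary~\ref{CorLeaves} says that on every component of this locus each tuple of automorphisms of determinant $1$ occurs as monodromy, independently at all legs and on all Tate modules.
\end{Example}

\begin{Corollary}\label{CorHecke}
Let $G$ be any split connected reductive group and let $b$ be totally non-basic. Then, at every level, the prime-to-$S$ Hecke orbit of any point of the central leaf meets all irreducible components of the leaf.
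\end{Corollary}

\begin{proof}
We show that every $G(\BA^S)$-orbit in $\Ig(k)$ meets every component of every $\Ig_K$. If $G'$ is simply connected this follows from Corollary~\ref{CorLeaves}(a), because $D(Q)$ is dense in $D(Q_S)$.

In general choose a central extension $\tilde G\to G$ by a split torus $Z_0$ such that $\tilde G$ has simply connected derived group, and choose lifts $\tilde b_v$. For a point $g$ of \eqref{EqPoints}, lift $g$ to $\tilde g\in\tilde G(\bA)$ and $\beta(g)$ to $\tilde\beta\in\tilde G(\bQ)$. Then $\tilde g^{-1}\tilde\beta\sigma(\tilde g)=\tilde bc$ with $c\in Z_0(\bA)$. Taking determinants shows that $\deg c\in X_*(Z_0)$ does not depend on the point. So we may change one $\tilde b_v$ by a central element such that $\deg c=0$. By Lang's theorem for the generalized Jacobians of $C$ we then have $c\in Z_0(\bQ)\,x\sigma(x)^{-1}$ for some $x\in Z_0(\bA)$, and $\tilde gx$ is a point of $\Ig^{\tilde b}$. So $\Ig^{\tilde b}(k)\to\Ig^b(k)$ is surjective, and the claim for $\tilde G$ implies the one for $G$.
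\end{proof}

Finally let $G'$ again be simply connected. Let $\mu_v$ be dominant coweights for which the closed affine Deligne--Lusztig varieties $X_{\le\mu_v}(b_v)$ are non-empty. These are equidimensional by \cite{HV}. By Zhou and Zhu~\cite{ZZ} and Nie~\cite{Nie}, the stabilizers in $J_v$ of their irreducible components are parahoric subgroups, and the number of $J_v$-orbits of components is $\dim V_{\mu_v}(\lambda_{b_v})$. Here $V_{\mu_v}$ is the representation of the complex dual group with highest weight $\mu_v$, and the weight $\lambda_{b_v}$ is the best integral approximation of $\nu_v$. Let $\CN$ be the Newton stratum of $b$ in the stack of global $G$-shtukas with legs $c_v$, bounds $\mu_v$, and level $K^S$. The determinant maps $\CN$ to the discrete set of isomorphism classes of $D$-shtukas with bounds $\det\mu_v$ and level $\det K^S$.

\begin{Corollary}\label{CorNewton}
Every fiber of the determinant on $\CN$ has exactly $\prod_{v\in S}\dim V_{\mu_v}(\lambda_{b_v})$ irreducible components. In particular, the fibers are irreducible if all $\mu_v$ are minuscule.
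\end{Corollary}

\begin{proof}
We work with perfections. Put $X_\mu:=\prod_vX_{\le\mu_v}(b_v)$. Regluing defines a morphism $\Ig\times X_\mu\to\CN$, which on points with values in any algebraically closed field is the quotient by $J_S\times K^S$. An irreducible component $W$ of $X_\mu$ is fixed pointwise by an open subgroup $K\subset\Gamma_S\times K^S$, and the geometric fibers of $\Ig_K\times W\to\CN$ are countable, hence of dimension zero. So the generic points of $\Ig\times X_\mu$ map to points of dimension $d+\dim X_\mu$, and every point of $\CN$ is a specialization of such a point. For the sets of irreducible components this gives
\[
\Irr(\CN)\;=\;\bigl(\Irr(\Ig)\times\Irr(X_\mu)\bigr)\big/(J_S\times K^S).
\]
A parahoric subgroup of $J_v$ contains the integral points of an unramified maximal torus, so by Lang's theorem its determinant is $D(O_v)$. By Theorem~\ref{ThmMain} each $J_S$-orbit in $\Irr(X_\mu)$ therefore contributes a principal homogeneous space under $D(Q)\backslash D(\BA)/D(O_S)\det K^S$, that is, one component in each fiber of the determinant.
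\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BL} B.~Bekka, A.~Lubotzky: \emph{Lattices with and lattices without spectral gap}, Groups Geom.\ Dyn.\ \textbf{5} (2011); arXiv:0909.1006.
\bibitem{CS} A.~Caraiani, P.~Scholze: \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann.\ of Math.\ \textbf{186} (2017).
\bibitem{Chai} C.-L.~Chai: \emph{Monodromy of Hecke-invariant subvarieties}, Pure Appl.\ Math.\ Q.\ \textbf{1} (2005).
\bibitem{CO} C.-L.~Chai, F.~Oort: \emph{Monodromy and irreducibility of leaves}, Ann.\ of Math.\ \textbf{173} (2011).
\bibitem{DvH} M.~D'Addezio, P.~van Hoften: \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.
\bibitem{HK} P.~Hamacher, W.~Kim: \emph{Point counting on Igusa varieties for function fields}, arXiv:2208.01069.
\bibitem{Harder68} G.~Harder: \emph{Halbeinfache Gruppenschemata \"uber vollst\"andigen Kurven}, Invent.\ Math.\ \textbf{6} (1968).
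\bibitem{Harder69} G.~Harder: \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent.\ Math.\ \textbf{7} (1969).
\bibitem{Harder75} G.~Harder: \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J.\ Reine Angew.\ Math.\ \textbf{274/275} (1975).
\bibitem{HS} U.~Hartl, R.~K.~Singh: \emph{Local shtukas and divisible local Anderson modules}, Canad.\ J.\ Math.\ \textbf{71} (2019); arXiv:1511.03697.
\bibitem{HV} U.~Hartl, E.~Viehmann: \emph{Foliations in deformation spaces of local $G$-shtukas}, Adv.\ Math.\ \textbf{229} (2012); arXiv:1002.2387.
\bibitem{vHX} P.~van Hoften, L.~X.~Xiao: \emph{Monodromy and irreducibility of Igusa varieties}, arXiv:2102.09870.
\bibitem{Igusa} J.~Igusa: \emph{On the algebraic theory of elliptic modular functions}, J.\ Math.\ Soc.\ Japan \textbf{20} (1968).
\bibitem{Kottwitz} R.~Kottwitz: \emph{Isocrystals with additional structure}, Compositio Math.\ \textbf{56} (1985).
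\bibitem{KS} A.~Kret, S.~W.~Shin: \emph{$H^0$ of Igusa varieties via automorphic forms}, arXiv:2102.10690.
\bibitem{Labesse} J.-P.~Labesse: \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque \textbf{257} (1999).
\bibitem{Margulis} G.~Margulis: \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{Neupert} S.~Neupert: \emph{Foliations and the cohomology of moduli spaces of bounded global $G$-shtukas}, arXiv:1610.05935.
\bibitem{NN} B.~C.~Ng\^o, T.~Ng\^o Dac: \emph{Comptage de $G$-chtoucas: la partie r\'eguli\`ere elliptique}, J.\ Inst.\ Math.\ Jussieu \textbf{7} (2008).
\bibitem{Nie} S.~Nie: \emph{Irreducible components of affine Deligne--Lusztig varieties}, Camb.\ J.\ Math.\ \textbf{10} (2022).
\bibitem{Pink} R.~Pink: \emph{Compact subgroups of linear algebraic groups}, J.\ Algebra \textbf{206} (1998).
\bibitem{Prasad77} G.~Prasad: \emph{Strong approximation for semi-simple groups over function fields}, Ann.\ of Math.\ \textbf{105} (1977).
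\bibitem{Prasad82} G.~Prasad: \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull.\ Soc.\ Math.\ France \textbf{110} (1982).
\bibitem{Stalder} N.~Stalder: \emph{The semisimplicity conjecture for $A$-motives}, Compositio Math.\ \textbf{146} (2010); arXiv:0809.0224.
\bibitem{Steinberg} R.~Steinberg: \emph{Regular elements of semisimple algebraic groups}, Publ.\ Math.\ IH\'ES \textbf{25} (1965).
\bibitem{Strauch} M.~Strauch: \emph{Galois actions on torsion points of one-dimensional formal modules}, J.\ Number Theory \textbf{130} (2010).
\bibitem{ZZ} R.~Zhou, Y.~Zhu: \emph{Twisted orbital integrals and irreducible components of affine Deligne--Lusztig varieties}, Camb.\ J.\ Math.\ \textbf{8} (2020).
\end{thebibliography}

\end{document}
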